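\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\MP}{\mathcal{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\val}{\operatorname{val}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\Slk}{\operatorname{Sl}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\maxtsat}{\textnormal{\textsc{max 2-sat}}}
\newcommand{\maxxor}{\textnormal{\textsc{max 2-xor}}}
\newcommand{\maxcut}{\textnormal{\textsc{max cut}}}
\newenvironment{thmpf}[1]{\begin{proof}[\textnormal{\textsc{#1:}} Proof]}{\end{proof}}

\title{Random MAX 2-SAT and Random MAX CUT\\ in Subexponential Time}
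\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How long does it take to find a best assignment for a random 2-\textsc{sat}
formula with $n$ variables and $\lfloor cn\rfloor$ clauses? We prove that for
every fixed density $c$, time $e^{o(n)}$ suffices with high probability. The
same is true of finding a maximum cut in a random graph with
$\lfloor cn\rfloor$ edges. In the worst case this is impossible under the
exponential time hypothesis.

We prove more: for every $\e>0$ there is a local algorithm, running in linear
time, whose output is \emph{exactly} optimal with probability at least
$e^{-\e n}$. We deduce that random \maxtsat\ has a linear-time approximation
scheme at every density, so that its limiting value is the best value
attainable by local algorithms.

The proofs start from the M\'ezard--Parisi formula. We show that its functional
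has a nonnegative fourth derivative along line segments, and that as a result
the messages describing an optimal solution can be recovered locally from a
small amount of side information.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we study the search for optimal solutions of random \maxtsat\ and
random \maxcut. Coppersmith, Gamarnik, Hajiaghayi and Sorkin~\cite{CGHS} showed
that both problems have a phase transition, at densities $1$ and $1/2$
respectively, beyond which linearly many constraints must be violated. We show
that neither this transition nor any higher constant density makes the search
exponentially hard.

The one deep result we use is the M\'ezard--Parisi formula, recently proved by
Panchenko~\cite{Pan} and by OpenAI~\cite{OAI}. We need only its statement, and
we assume nothing about its optimizers.

\subsection{Outlook}

The principal questions of~\cite{CGHS} about the \emph{value} of a random
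instance now have answers. The optimum per variable converges~\cite{BGT}, and
its limit is given by a variational formula~\cite{Pan,OAI}. For large density
the maximum cut is governed by the Parisi constant~\cite{DMS}. For $k\geq3$ the
satisfiability threshold exists~\cite{Car}, coincides with the threshold of the
maximization problem~\cite{PanSat}, and has been determined~\cite{AV}.

None of this says how to find a solution. For independent sets in graphs of
large degree~\cite{GS}, and for cuts in $k$-uniform hypergraphs of large degree
with $k\geq4$ even~\cite{CGPR}, local algorithms provably fall short of the
optimum. Our results place the two problems of~\cite{CGHS} on the other side of
this divide, at all densities.

\subsection{Problem and motivations}

In the worst case, \maxtsat\ and \maxcut\ can be solved in time about
$2^{\omega n/3}$, with $\omega$ the exponent of matrix
multiplication~\cite{Wil}. Under the exponential time hypothesis they cannot be
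solved in time $e^{o(n)}$, even with $O(n)$ constraints~\cite{IPZ}. For random
instances, Scott and Sorkin~\cite{SS} obtained linear expected time up to and
through the scaling window of the giant component. The exact algorithms we know
of for fixed densities above the phase transitions have exponential time bounds;
see~\cite{Kut} for recent work.

Approximation is best understood in the dense limit. Following
Subag~\cite{Sub}, Montanari~\cite{Mon} found near-optimal states of the
Sherrington--Kirkpatrick model, assuming that its Parisi measure has no gap. The
absence of a gap has since been proved by Lopatto~\cite{Lop} and, at zero
temperature, by Chen~\cite{Chen}. El Alaoui, Montanari and Sellke~\cite{AMS}
gave a corresponding local algorithm for cuts of random $d$-regular graphs, with
error $o_d(\sqrt d)\,n$. These arguments rest on Gaussian structure. At a fixed
density they leave a linear error, and they do not address exact optimization.

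\section{Notation and model}

Variables, which we also call vertices or spins, take values $\pm1$. A
constraint $e$ consists of an ordered pair of vertices $u,v$ and two signs
$\eta,\eta'$. It costs $\kappa_e(\sigma)=\kappa(\eta\sigma_u,\eta'\sigma_v)$,
where
\[
 \kappa(\xi,\xi')=\mathbf 1\{\xi=\xi'=1\}\ \text{ for \maxtsat},\qquad
 \kappa(\xi,\xi')=\mathbf 1\{\xi=\xi'\}\ \text{ for \maxxor}.
\]
A random instance has $m=\lfloor cn\rfloor$ constraints, with all vertices and
signs independent and uniform. \maxcut\ is \maxxor\ with all signs positive. We
minimize $H=\sum_e\kappa_e$, and write $d=2c$ for the average degree. The
probability of having no loops or repeated pairs is bounded away from zero, so
our statements also hold for proper formulas and for the simple graph $G(n,m)$.
``W.h.p.'' means with probability tending to one as $n\to\infty$.

A \emph{local algorithm} gives independent random labels to the vertices and to
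the constraints, drawn from fixed laws on finite sets. If the neighborhood of a
vertex, out to a fixed radius, is a tree of at most a fixed size, the vertex
takes its value from a table indexed by the labelled neighborhood. Otherwise it
tosses a coin. Nothing here depends on $n$, and the running time is linear. In
our constructions we may ignore the size limit and the cycles: for a large
limit, w.h.p.\ at most $\e n$ vertices toss coins, and these all come out as
desired with probability at least $2^{-\e n}$.

Until Section~\ref{sec:cut} we treat \maxtsat\ and \maxxor, and we write
$F=\lim_n n^{-1}\E\min H$.

\section{Summary of results}

Each of the following theorems holds for \maxtsat, \maxxor\ and \maxcut, and for
every constant $c>0$.

\begin{theorem}\label{thm:main}
For every $\e>0$ there is a local algorithm with the following property.
W.h.p.\ the random instance is such that the algorithm outputs an optimal
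assignment with probability at least $e^{-\e n}$.
\end{theorem}

\begin{theorem}\label{thm:exact}
For every $\e>0$ there is a randomized algorithm, using time $O(e^{\e n})$ and
polynomial space, that w.h.p.\ outputs an optimal assignment. There is also a
single randomized algorithm that produces a sequence of assignments and w.h.p.\
reaches an optimal one within time $e^{o(n)}$.
\end{theorem}

\begin{theorem}\label{thm:approx}
For every $\e>0$ there is a local algorithm whose output $\sigma$ w.h.p.\
satisfies $H(\sigma)\leq\min H+\e n$.
\end{theorem}

The algorithms do not certify that their output is optimal, and we obtain no
rate for the $o(n)$.

Here is the plan. Section~\ref{sec:casc} sets up the M\'ezard--Parisi
functional. Its arguments are laws of hierarchical messages, whose levels we
index by temperature. Section~\ref{sec:conv} proves that mixtures of
near-optimal laws are near-optimal. This depends on the constraints being binary
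and the spins symmetric.

Section~\ref{sec:decode} is the core. On a Poisson tree, replace a small
fraction of the branches by independent near-optimal messages, which we call
\emph{fields}. We show that the nearby fields almost determine every other
message, within a radius that does not depend on the number of levels.

Section~\ref{sec:exact} transfers this to the random instance. As there are few
fields, we can afford to guess them. The decoded messages then confine an
optimal assignment to the solutions of a 2-\textsc{cnf} formula, on which small
moves do not change the cost. Section~\ref{sec:approx} converts rare exact
success into typical approximate success, and Section~\ref{sec:cut} removes the
random signs.

\section{Cascades and the M\'ezard--Parisi formula}\label{sec:casc}

\subsection{Cascades}

Fix a small $\tau>0$. Constants never depend on $\tau$ or on the number $r$
below. A \emph{cascade} is a finite probability space $(\Omega,P)$ with a
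filtration $\F^0\subseteq\dots\subseteq\F^r$, running from trivial to discrete,
whose steps have temperatures $\theta_1\geq\dots\geq\theta_r\geq\tau$. The
\emph{value} of a function $f$ on $\Omega$ is $\val f=f^0$, where
\[
 f^r=f,\qquad f^{j-1}=-\theta_j\ln\E\bigl[e^{-f^j/\theta_j}\mid\F^{j-1}\bigr].
\]
The \emph{tilt} $P^f$ has density $\prod_j e^{-(f^j-f^{j-1})/\theta_j}$. We write
$\val^f$ and $\E^f$ for values and expectations in the tilted cascade. Steps of
equal temperature may be merged or subdivided without effect. In a product of
cascades the steps are interleaved by temperature.

Let $\F_\theta$ be generated by the steps of temperature greater than $\theta$,
and let $f_\theta$ be the corresponding $f^j$. Let $\KL(Q|\mathcal G)$ be the
relative entropy of $Q$ with respect to $P$, both restricted to $\mathcal G$.
Induction on the number of steps gives the standard identities
\begin{align}
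 \val f&=\min_Q\Bigl\{\E_Qf+\int_0^\infty\KL(Q|\F_s)\,ds\Bigr\},
   \quad\text{attained at }Q=P^f,\label{var}\\
 \val(f+g)&=\val f+\val^fg\ \leq\ \val f+\E^fg,\label{chain}\\
 \ln\frac{dP^f}{dP}\Big|_{\F_\theta}
   &=-\int_\theta^\infty(f_\theta-f_s)\,\frac{ds}{s^2}.\label{dens}
\end{align}
In particular, if $0\leq f\leq M$ and $\theta_j\geq\theta$, the density of the
tilt on $\F^j$ lies between $e^{-M/\theta}$ and $e^{M/\theta}$. Tilting by $f$
and then by $g$ is tilting by $f+g$. For functions of separate factors of a
product, values add and tilts multiply. All of this also holds conditionally on
any $\F^j$.

\begin{lemma}\label{lem:temp}
\textup{(a)} If all temperatures are at most $\theta$, then
$\val(\min_{i\leq q}f_i)\geq\min_i\val f_i-\theta\ln q$.

\textup{(b)} Let $0\leq f\leq M$. Replace the temperatures by a nonincreasing
sequence $\theta_j+h_j$, where $h_j=0$ unless both $\theta_j$ and $\theta_j+h_j$
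are at least $\theta_*>0$. Then each $f^j$ changes by at most
$\max_i|h_i|\,M/\theta_*$. If $\sum_j|h_j-h_{j+1}|\leq h\leq1$, with
$h_{r+1}=0$, then the log-density of the tilt changes by $O(h)$, and $\val f$
changes by
\[
 \sum_j(h_j-h_{j+1})\KL(P^f|\F^j)+O(h^2).
\]
The implied constants depend on $\theta_*$, and polynomially on $M$.
\end{lemma}

\begin{proof}
(a) The map $e^{-f/\theta}\mapsto e^{-(\val f)/\theta}$ is an iterated $L^p$ norm
with exponents $\theta/\theta_j\geq1$. Apply Minkowski's inequality.

(b) By~\eqref{var}, the change in value lies between the displayed sum
evaluated at the old tilt and at the new one. Each sum is $\sum_jh_j$ times the
$j$th increment of relative entropy. The increments that occur are nonnegative
and total at most $M/\theta_*$. Applied conditionally, this proves the first
claim. Next, the change in the sequence $1/\theta_j$ has total variation $O(h)$,
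and $f^j$ is unchanged from the last altered step on. Summation by parts shows
that $\sum_{i\leq j}(f^i-f^{i-1})/\theta_i$ changes by $O(h)$ for every $j$. So
the relative entropies of the two tilts differ by $O(h)$, which proves the
expansion.
\end{proof}

\subsection{Messages}

\begin{lemma}\label{lem:psd}
Let $g$ be a real kernel such that $1-e^{-g/\tau}$ is positive semidefinite. Fix
a base cascade, and consider functions $x$ of the base and of a private cascade
belonging to $x$. Then $(x,x')\mapsto\val g(x,x')$ is positive semidefinite,
where the two arguments share the base and use independent private cascades.
\end{lemma}

\begin{proof}
Take finitely many such functions, and insert trivial steps so that all have the
same temperatures. If $u$ is positive semidefinite with $u<1$, then $|u|<1$. By
the Schur product theorem, $-\ln(1-u)$ and $1-(1-u)^p$, for $0<p\leq1$, are then
positive semidefinite too.

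Fix an atom of the base at step $j$, and view $g^j$ as a kernel on private
atoms. Suppose that $1-e^{-g^j/\theta_j}$ is always positive semidefinite. Then
so is $1-e^{-g^{j-1}/\theta_j}$, which is its average over the shared step and
the two independent private steps. Taking $p=\theta_j/\theta_{j-1}$ continues
the induction. We begin with $p=\tau/\theta_r$ and end by taking the logarithm.
\end{proof}

A \emph{message} $x$ is a cascade together with a $\pm1$-valued function on it.
Both of our kernels $\kappa$ satisfy the hypothesis of Lemma~\ref{lem:psd},
since $1-e^{-\kappa/\tau}$ is a positive multiple of $\kappa$. Thus
\[
 \ip{x}{x'}=\val\kappa(x,x')\in[0,1]
\]
maps messages into the unit ball of a Hilbert space. Measures on messages will
have countable support, and inside an inner product a measure stands for its
integral. For operators, $\|\cdot\|$ is the Hilbert--Schmidt norm, and
$\Delta^{\otimes2}$ is the rank-one operator of a vector $\Delta$. The
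\emph{state} $x_\theta$ is the random message obtained by conditioning $x$ on
$\F_\theta$.

Consider a finite tree of constraints, whose spins are fair coins of temperature
$\tau$. Attach messages $x^1,\dots,x^N$ to it by terms
$\kappa(\eta_i\sigma_{v_i},x^i)$, and let $f$ be the total cost. The
\emph{output} at a vertex $v$ with sign $\eta$ is the message $y$ formed by the
tilt $P^f$ and the function $\eta\sigma_v$. For $\theta\geq\tau$, its state
$y_\theta$ is the output computed from the states $x^i_\theta$.

By~\eqref{chain}, attaching one more message $z$ at $v$ raises the value by
$\ip yz$. This gives the following fact, which we call \emph{linearity}. The
value of a tree is affine in each input, and the gradient is a message.
Likewise $\ip yz$ is affine in each input, and the gradient is a difference of
two messages. In particular, if the inputs change to $\tilde x^i$, then
\begin{equation}\label{holder}
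 \|y-\tilde y\|^2\leq4\sum_i\|x^i-\tilde x^i\|.
\end{equation}

Suppose that $x'$ arises from $x$ by a monotone change of temperatures that
raises those above $\theta_*$ by at most $h$ and fixes the rest. Then
$\ip x{x'}\geq\ip xx$ by~\eqref{var}, so Lemma~\ref{lem:temp}(b) gives
\begin{equation}\label{shift}
 \|x'-x\|^2\leq h/\theta_*.
\end{equation}

\begin{lemma}\label{lem:compact}
\textup{(a)} For each $\gamma>0$ there is $C_\gamma$ such that every random
difference $\Delta$ of two messages satisfies
$\E\|\Delta\|^2\leq\gamma+C_\gamma\|\E\Delta^{\otimes2}\|$.

\textup{(b)} If $x_\theta,\tilde x_\theta$ are independent copies of the state of
a message $x$, then
$\E\|x-x_\theta\|^2\leq4e^{1/\theta}\,\E\|x_\theta-\tilde x_\theta\|$.
\end{lemma}

\begin{proof}
(a) We claim that messages can be divided into boundedly many classes, so that
$\ip xz$ moves by at most $\gamma/8$ when $z$ moves within its class, whatever
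$x$ may be. This suffices, because $\|\Delta\|^2\leq2\sup_z|\ip\Delta z|$ is then
at most $\gamma+C\sum_z\ip\Delta z^2$, summed over class representatives.

For a message $x$ and $\xi=\pm1$ put $e_x(\xi)=\val\mathbf 1\{x\neq\xi\}$.
Pointwise, $\kappa(x,z)$ is the minimum over $\xi,\xi'$ of
$\kappa(\xi,\xi')+\mathbf 1\{x\neq\xi\}+\mathbf 1\{z\neq\xi'\}$. So by
Lemma~\ref{lem:temp}(a), $\ip{x_\theta}{z_\theta}$ is within $\theta\ln4$ of
\[
 \min_{\xi,\xi'}\bigl[\kappa(\xi,\xi')+e_{x_\theta}(\xi)+e_{z_\theta}(\xi')\bigr].
\]
Take $\theta$ small. Lower all temperatures above a large $\Theta$ to $\Theta$;
by the inequalities of Jensen and Hoeffding this changes $\ip xz$ by at most
$1/\Theta$. Round the temperatures in $(\theta,\Theta)$ up to a fine grid, using
Lemma~\ref{lem:temp}(b). Up to a uniformly small error, $\ip xz$ is now a fixed
continuous function of the iterated conditional laws of $e_{x_\theta}$ and
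$e_{z_\theta}$, with a fixed number of iterations. These laws range over a
compact metric space, which proves the claim.

(b) Fix a realization $z$ of $\tilde x_\theta$. Then $\ip xz$ is the value of
$\ip{x_\theta}z$, and $\ip xx$ is the value of $\ip{x_\theta}{x'_\theta}$ for an
independent copy $x'$. By~\eqref{chain} and~\eqref{dens}, these differ from
$\ip zz$ by at most $e^{1/\theta}\E\|x_\theta-z\|$ and twice that, respectively.
Expand $\|x-z\|^2$ and average over $z$.
\end{proof}

\subsection{The formula}

For a finite measure $\lambda$ on messages, attach a Poisson process of messages
of intensity $\lambda$ to a single vertex, with uniform signs. Let $V(\lambda)$
be the expected value of this star. For a law $\nu$, let $\Gamma\nu$ be the law
of the star's output when $\lambda=d\nu$ and the output sign is uniform. The
M\'ezard--Parisi functional is
\[
 \MP(\nu)=V(d\nu)-\tfrac d2\|\nu\|^2 .
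\]
By linearity, the derivative of $V(d\nu)$ in a direction $\mu$ is
$d\ip{\Gamma\nu}\mu$.

We recall the interpolation of Guerra~\cite{Gue}, Franz and Leone~\cite{FL}, and
Panchenko and Talagrand~\cite{PT}. The system $H_t$ has $n$ spins and
$\mathrm{Poisson}(tcn)$ random constraints. In addition each vertex has
$\mathrm{Poisson}((1-t)d)$ \emph{fields}, that is, messages of law $\nu$ attached
with uniform signs. Let $[\cdot,\cdot]$ be the form given by Lemma~\ref{lem:psd}
when the base is the tilted system. It agrees with $\ip\cdot\cdot$ on messages.
Let $G$ be the uniform law on the $2n$ functions $\pm\sigma_v$. On average, a new
constraint raises the value by $[G,G]$ and a new field by $[G,\nu]$. Hence
\begin{equation}\label{guerra}
 \varphi(t)=\tfrac1n\E\val H_t-(1-t)\tfrac d2\|\nu\|^2
 \quad\text{has}\quad
 \varphi'(t)=\tfrac d2\,\E[G-\nu,G-\nu]\geq0 .
\end{equation}
Now $\varphi(0)=\MP(\nu)$ and $\min H\leq\val H\leq\min H+\tau n$. So the
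\emph{deficit} $D(\nu)=F+\tau-\MP(\nu)$ is nonnegative for every $\nu$.

\begin{theorem}[{\cite[Theorem 2.1]{Pan}; see also \cite{OAI}}]\label{thm:MP}
For \maxtsat\ and \maxxor\ and every $\tau>0$, we have
$\lim_n n^{-1}\E\val H=\sup_\nu\MP(\nu)$. The supremum may be restricted to
finitely supported laws that are invariant under $x\mapsto-x$.
\end{theorem}

This is the case $K=2$ of the cited theorem, for $K$-sat and for the diluted
$K$-spin model with $\pm1$ couplings. A trial $(r,\zeta,h_0)$ there is a message
with steps of temperatures $\tau/\zeta_j$, followed by a step of temperature
$\tau$ that draws a sign of mean $h_0$; see~\cite[Section~2]{PanSat} for the
recursive form. The random signs symmetrize its law. Approximating $h_0$ by step
functions makes the cascade finite.

From now on $\pi=\pi_\tau$ is such a law with $D(\pi)\leq2\tau$, and all fields
have law $\pi$. In Sections~\ref{sec:conv} and~\ref{sec:decode}, $o(1)$ and
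$\limsup$ refer to $\tau\to0$.

\section{Near-optimal message laws}\label{sec:conv}

Given two laws $\nu_0,\nu_1$, write $\nu_s=(1-s)\nu_0+s\nu_1$.

\begin{lemma}\label{lem:four}
The function $v(s)=V(d\nu_s)$ satisfies $v''\geq0$ and $v''''\geq0$.
\end{lemma}

A Gaussian counterpart of the first inequality appears in~\cite{CIM}. The second
plays a part similar to Lopatto's crossing argument~\cite{Lop}.

\begin{proof}
We split the star into two halves. For a finite set $A$ of signed messages, let
$f_A(\xi)$ be its cost when the central spin is $\xi$, and write
\[
 e^{-f_A(\xi)/\tau}=e^{-g_A/\tau}(1+\xi m_A),\qquad |m_A|<1 .
\]
In the star $A\cup B$, averaging over the spin leaves
$g_A+g_B-\tau\ln(1+m_Am_B)$. Reversing all signs in $B$ preserves $g_B$ and
negates $m_B$. It also preserves the law of a Poisson set $B$. So by~\eqref{chain},
\[
 V(\lambda+\lambda')=V(\lambda)+V(\lambda')
   +\E\val^{g_A+g_B}\bigl(-\tau\ln(1-m_Am_B)\bigr),
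\]
where $A$ and $B$ are independent with intensities $\lambda$ and $\lambda'$. The
tilt by $g_A+g_B$ is a product. By Lemma~\ref{lem:psd}, the last term is
therefore a positive semidefinite kernel in $(\lambda,\lambda')$.

Taking intensities $d\nu_{s_i}/2$, we obtain
$\sum_{i,j}c_ic_j\,v((s_i+s_j)/2)\geq0$ whenever $\sum_ic_i=0$. With equally
spaced $s_i$, the choices $(1,-1)$ and $(1,-2,1)$ give the second and fourth
differences of the smooth function $v$.
\end{proof}

\begin{lemma}\label{lem:deficit}
For all laws,
\begin{gather}
 D(\Gamma\nu)+\tfrac d2\|\Gamma\nu-\nu\|^2\leq D(\nu),\qquad
 D(\nu')\leq3D(\nu)+d\|\nu'-\nu\|^2,\label{ascent}\\
 D(\nu_s)\leq D_*+\sqrt{dD_*}\,\|\nu_1-\nu_0\|,\qquad
 \text{where }D_*=\max\{D(\nu_0),D(\nu_1)\}.\label{segment}
\end{gather}
\end{lemma}

\begin{proof}
Convexity of $V$ gives
$\MP(\nu')-\MP(\nu)\geq\frac d2(\|\nu-\Gamma\nu\|^2-\|\nu'-\Gamma\nu\|^2)$, and
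\eqref{ascent} follows. The function $p(s)=\MP(\nu_s)$ differs from $v$ by a
quadratic, so $p''''\geq0$. It therefore lies above the cubic having the same
values and slopes at $0$ and $1$. That cubic is at least
$\min\{p(0),p(1)\}-(|p'(0)|+|p'(1)|)/4$. Finally, for $i=0,1$,
\[
 |p'(i)|=d\,|\ip{\Gamma\nu_i-\nu_i}{\nu_1-\nu_0}|
 \leq\sqrt{2dD_*}\,\|\nu_1-\nu_0\|.\qedhere
\]
\end{proof}

Fix $t\in(0,1)$, and put
\[
 \Phi\nu=t\,\Gamma\nu+(1-t)\pi,\qquad\rho_k=\Phi^k\pi .
\]
By~\eqref{ascent}, both $\|\rho_k-\pi\|$ and $D(\rho_k)$ are $o(1)$ for fixed
$k$. Let $\Phi'_{k,K}$ be the derivative of $\Phi^K$ at $\rho_k$.

\begin{lemma}\label{lem:stable}
Let $\mu$ be a difference of two laws, possibly depending on $\tau$. Then
\[
 \limsup\|\Phi'_{k,K}\mu\|\leq t^{K/2}\limsup\|\mu\| .
\]
\end{lemma}

\begin{proof}
Let $T$ be the derivative of $\Gamma$ at $\pi$, acting on signed measures of
total mass zero. Thus $T\mu$ is $d$ times the output measure of a star with one
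extra input drawn from $\mu$. The form $\ip{T\mu}{\mu'}$ is $d$ times the expected
value of a star with two extra inputs, integrated against $\mu$ and $\mu'$, so it
is symmetric. By linearity, changing the laws of the other inputs by $o(1)$ has
an $o(1)$ effect on any fixed power of $T$. In particular
$\Phi'_{k,K}\mu=t^KT^K\mu+o(1)$.

Put $u=\sqrt t$ and $\bar\nu=u\nu+(1-u)\pi$. Consider
\[
 \mathcal L(\nu)=D(\bar\nu)+\tfrac d2u(1-u)\|\nu-\pi\|^2
 =\text{const}-V(d\bar\nu)+\tfrac d2u\|\nu\|^2 .
\]
Convexity of $V$ shows that
$\mathcal L(\Gamma\bar\nu)\leq\mathcal L(\nu)-\frac d2u\|\Gamma\bar\nu-\nu\|^2$.
Start the iteration $\nu\mapsto\Gamma\bar\nu$ at $\pi+s(\nu'-\pi)$, where $\nu'$
is any law. Initially $\mathcal L\leq Cs^2+o(1)$, by~\eqref{ascent}. So the $j$th
iterate is within $Cs+o(1)$ of $\pi$, with $C$ independent of $j$. That iterate
equals $\pi+su^jT^j(\nu'-\pi)+O_j(s^2)+o(1)$. Letting $\tau\to0$ and then
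$s\to0$, and subtracting two such terms, gives
$\limsup\|T^j\mu\|\leq Cu^{-j}$.

By symmetry and Cauchy--Schwarz, $\|T^j\mu\|$ is log-convex in $j$. Hence
$\|T^K\mu\|\leq\|\mu\|^{1-K/j}\|T^j\mu\|^{K/j}$ for $j>K$. Letting $\tau\to0$ and
then $j\to\infty$ yields $\limsup\|T^K\mu\|\leq u^{-K}\limsup\|\mu\|$.
\end{proof}

\section{Decoding messages on a tree}\label{sec:decode}

A sample $x$ of $\rho_k$ is the output of a random tree. For $k=0$ the tree is a
\emph{leaf}, carrying a message of law $\pi$. For $k>0$ it is a field with
probability $1-t$, and otherwise a vertex with $\mathrm{Poisson}(d)$ inputs of
law $\rho_{k-1}$. For fixed $k$, its size has finite exponential moments of all
orders. Expectations involving $x_\theta$ average over the tree, its messages,
and then the cascade of $x$.

The \emph{observation} $\Y_\theta$ consists of the signed tree, the messages at
its fields, and the outcomes of their steps of temperature above $\theta$. It
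does not include the messages at the leaves. Put
\[
 \Sigma_k(\theta)=\E\Cov(x_\theta\mid\Y_\theta).
\]
We shall make this small by taking $k$ large, \emph{before} letting $\tau\to0$.
This is a uniform version of what Aldous and Bandyopadhyay~\cite{AB} call
endogeny.

\subsection{Regular temperatures}

With all inputs independent of law $\rho_k$, consider three functions of
$\theta$: the mean $\E\ip{x_\theta}{x'_\theta}^2$, and the means
$\E\KL(P^f|\F_\theta)$ for the Poisson star and for the edge $f=\kappa(x,x')$.
All three are monotone, the first because $\ip{x_\theta}{x'_\theta}$ is a
nonnegative submartingale as $\theta$ decreases. They are uniformly bounded for
$\theta\geq\theta_*>0$. By Helly's theorem we may restrict $\tau$ to a sequence
along which they converge pointwise for every $k$. Call $\theta$ \emph{regular}
if all the limits are continuous at $\theta$. Only countably many temperatures
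are not regular. Define
\[
 U_k(\theta)=\sup\bigl\{\limsup\|\Sigma_k(s)\|:\ s\geq\theta\text{ regular}\bigr\}.
\]

\begin{proposition}\label{prop:decode}
For every $\theta>0$, $\inf_kU_k(\theta)=0$.
\end{proposition}

Given $h>0$, let $\nu^{\theta}$ be the law $\nu$ with all temperatures above
$\theta$ raised by $h$.

\begin{lemma}\label{lem:regular}
Let $\theta\geq\theta_*$ be regular, and let $x$ have law $\rho_k$.

\textup{(a)} $\limsup\,\sup_{s\in[\theta-h,\theta]}\E\|x_s-x_\theta\|$ tends to
$0$ with $h$.

\textup{(b)} $D(\rho_k^\theta)\leq Ch^2+o(1)$, where $C$ depends only on $d$ and
$\theta_*$.
\end{lemma}

\begin{proof}
(a) Put $g_s=\ip{x_s}{x'_s}$. The submartingale property gives
$\E(g_s-g_\theta)^2\leq\E g_s^2-\E g_\theta^2$, which is small by regularity. Let
$\Delta$ be the difference of two conditionally independent copies of $x_s$ given
$x$ and $\F_\theta$, and define $\Delta'$ from $x'$ in the same way. Then
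$\|\E\Delta^{\otimes2}\|^2=\E\ip\Delta{\Delta'}^2\leq16\,\E(g_s-g_\theta)^2$. Now
apply both parts of Lemma~\ref{lem:compact}.

(b) Let $S(\theta)$ be the mean relative entropy of the star on $\F_\theta$,
minus $d/2$ times that of the edge. By Lemma~\ref{lem:temp}(b),
$\MP(\rho_k^\theta)=\MP(\rho_k)+hS(\theta)+O(h^2)$. For $0<a<a'$, move each
temperature $s$ to $s+h'(\min\{s,a'\}-a)_+$. This is allowed for small $h'$ of
either sign, and it changes $\MP(\rho_k)$ by $h'\int_a^{a'}S+O(h'^2)$. Since
$D(\rho_k)=o(1)$ and deficits are nonnegative, the integral is $o(1)$. So the
limit of $S$ vanishes at its points of continuity.
\end{proof}

We also need an elementary estimate. Suppose that $(\omega,\omega')$ has density
proportional to $e^g$ with respect to a product measure. Then its mutual
information satisfies
\begin{equation}\label{MI}
 I(\omega;\omega')\asymp
 \E\bigl(g(\omega,\omega')-g(\tilde\omega,\omega')
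   -g(\omega,\tilde\omega')+g(\tilde\omega,\tilde\omega')\bigr)^2 ,
\end{equation}
where on the right the two pairs are independent samples of the product measure.
The constants depend only on a bound for the oscillation of $g$. Indeed, when a
log-likelihood ratio is bounded, the relative entropy is comparable to its
variance. Comparing with the product of the marginals gives the lower bound.
Comparing with the product measure tilted by the additive part of $g$ gives the
upper bound.

\subsection{Crossing a short interval of temperatures}

\begin{lemma}\label{lem:window}
Given $0<\theta_*<\Theta$ and $\gamma>0$, there are $w,\gamma'>0$ and $R$ such
that, for every $k$ and every regular $a\in[\theta_*,\Theta]$,
\[
 U_k(a)\leq\gamma'\quad\Longrightarrow\quad U_{k+R}(a-w)\leq\gamma .
\]
\end{lemma}

\begin{proof}
We choose $R$ large, then $h$ small with $w=h^2$, and then $\gamma'$ small.
Constants $C$ are independent of $R$. All constants are independent of $k$, $a$
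and the regular temperature $b\in[a-w,a)$ that we now fix. View a sample $x$ of
$\rho_{k+R}$ as the output of a depth-$R$ tree whose leaves $x^i$ have law
$\rho_k$. Call $(b,a]$ the window.

\emph{Delaying the leaves has little effect.} Give the fields the law $\pi^b$.
Give the leaves either the law $\rho_k^b$ (``early'') or the law $\rho_k^a$
(``late''). In either case the output laws satisfy
$\nu_{j+1}=t\Gamma\nu_j+(1-t)\pi^b$. By Lemma~\ref{lem:regular}(b)
and~\eqref{shift}, $D(\nu_0)$ and $D(\pi^b)$ are at most $Ch^2+o(1)$, and
$\|\nu_0-\pi^b\|^2\leq Ch+o(1)$. By~\eqref{ascent},
\[
 \|\nu_{j+1}-\pi^b\|\leq t\|\nu_j-\pi^b\|+\sqrt{2D(\nu_j)/d}.
\]
Together with~\eqref{segment}, this gives by induction
$D(\nu_j)\leq C_jh^{1+2^{-j}}+o(1)$. Hence, for $h$ small in terms of $R$,
\begin{equation}\label{earlylate}
 \limsup\|\nu_R^{\rm early}-\nu_R^{\rm late}\|^2\leq Ct^{2R}h .
\end{equation}

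\emph{The effect is a mutual information.} Join the outputs of two independent
trees by $\kappa$. The squared norm in~\eqref{earlylate} is the expected double
difference of the value of the joined system, as each tree is switched between
early and late. (The values of the separate trees cancel.)

Return to the unshifted temperatures, raise all those in the window to $a$, and
call the result the collapsed system. Let $Q$ be the tilt of the collapsed
joined system. In the first tree, let $X$ record all steps originally above $b$.
Let $Y$ record all steps above $a$, and the window steps of the fields. Define
$X',Y'$ in the second tree likewise. By Lemma~\ref{lem:temp}(b), the four values
equal the collapsed value plus
\[
 h\KL(Q|X,X'),\quad h\KL(Q|Y,X'),\quad h\KL(Q|X,Y'),\quad h\KL(Q|Y,Y'),
\]
with expected errors $O_R(h^2)$. Before tilting the two trees are independent, so
the double difference of these relative entropies is $I_Q(X;X'\mid Y,Y')$.

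Let $Q_1,Q_2$ be the tilts of the separate collapsed trees. By~\eqref{dens}, the
law of $(X,X')$ under $Q$, given $(Y,Y')$, has density proportional to
$\exp(-\ip{x_b}{x'_b}/a)$ with respect to $Q_1(\cdot|Y)\otimes Q_2(\cdot|Y')$. The
law of $(Y,Y')$ has density at least $1/C$ with respect to $Q_1\otimes Q_2$. So
\eqref{MI} and~\eqref{earlylate} give, for small $h$,
\begin{equation}\label{smallcov}
 \limsup\|\E\Cov_{Q_1}(x_b\mid Y)\|^2\leq Ct^{2R}.
\end{equation}

\emph{An estimator.} Let $\hat x$ be the output of the collapsed tree conditioned
on $Y$. Its inputs are the states of the fields at $b$ and collapsed versions of
the leaf states $x^i_a$. Its own state at $b$ is $x_b$. By~\eqref{smallcov} and
Lemma~\ref{lem:compact}, $\limsup\E\|\hat x-x_b\|^2$ is as small as we please when
$R$ is large. This holds under $Q_1$, and hence under the uncollapsed tilt, which
is within $O_R(w)$ of it in mean total variation.

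Now replace the $i$th leaf input of $\hat x$ by a fresh sample of $x^i_a$, drawn
from its conditional law given the observation $\Y_a$ inside that leaf. By
\eqref{dens}, \eqref{holder}, \eqref{shift} and Lemma~\ref{lem:compact}(a), this
moves $\hat x$ very little in mean square, once $w$ and $\gamma'$ are small. The
new message is a function of $\Y_b$ and independent randomness. So the trace of
$\Sigma_{k+R}(b)$, and with it the norm, has $\limsup$ at most $\gamma$.

For regular $\theta\geq a$, make the same replacement directly in $x_\theta$,
resampling the leaf states $x^i_\theta$ given their observations at $\theta$.
\end{proof}

\subsection{Small errors contract}

\begin{lemma}\label{lem:contract}
Given $\theta_*>0$, there are $K$, $\gamma>0$ and $\Theta$ such that the
following holds for all $k$ and $\theta\geq\theta_*$. If $U_k(\theta)\leq\gamma$
or $\theta\geq\Theta$, then $U_{k+K}(\theta)\leq\frac12U_k(\theta)$.
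\end{lemma}

\begin{proof}
The hypothesis persists when $\theta$ increases, so it suffices to bound
$\limsup\|\Sigma_{k+K}(\theta)\|$ for regular $\theta$. Constants $C$ depend only
on $\theta_*$. Constants $C_K$ may also depend on $K$ and $d$.

View a sample of $\rho_{k+K}$ as the output of a depth-$K$ tree $\mathcal T$ with
$N$ leaves of law $\rho_k$. Let $\omega_i$ comprise the tree and messages inside
leaf $i$, and the outcomes of its steps above $\theta$. Let $\tilde\omega_i$ be a
conditionally independent copy given that leaf's observation $\Y_\theta$. In this
proof, $\E$ refers to the law before tilting by the cost of $\mathcal T$. Under
it, given $\mathcal T$, the pairs $(\omega_i,\tilde\omega_i)$ and the fields of
$\mathcal T$ are independent. Let $L(\omega)$ be the log-density~\eqref{dens} of
the tilt, and let $g(\omega)$ be the output state at $\theta$. Let $\Delta_i$ be
the change in $g$ when $\omega_i$ is replaced by $\tilde\omega_i$. Put
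\[
 M_K=\E\sum_ie^{L(\omega)}\Delta_i^{\otimes2},
 \qquad\text{so that }M_0=2\Sigma_k(\theta).
\]

\emph{Changing one leaf.} We claim that
\begin{equation}\label{linear}
 \limsup\|M_K\|\leq Ct^{K/2}\limsup\|\Sigma_k(\theta)\| .
\end{equation}
Build a special message as follows. Run a leaf down to temperature $\theta$,
obtaining $\omega_i$. Draw $\tilde\omega_i$ in a step of temperature $\theta$. Run
the two resulting states independently, and let a fair coin decide which of them
supplies the final sign. Let $\mu$ be the law of this message when the coin has
temperature $\theta$, minus its law when the coin has temperature $\theta-h$.

Join two independent trees as before, and make one leaf in each special. Then
$\|\Phi'_{k,K}\mu\|^2$ is the expected sum, over the choices of these two leaves,
of the double difference of the value with respect to the two coin temperatures.
Collapse $[\theta-h,\theta]$ to $\theta$, and let $Q$ be the resulting tilt. Let
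$\mathcal E_s$ record all steps originally above $s$, other than the two coins.
By Lemma~\ref{lem:temp}(b), the double difference is
\[
 \int_{\theta-h}^\theta I_Q(\text{coin};\text{coin}'\mid\mathcal E_s)\,ds+O(h^2).
\]

Given $\mathcal E_s$, the law of the coins is proportional to $e^{-f/\theta}$,
where $f$ is the conditional value with both coins fixed. The oscillation of $f$
is at most $2$. Its double difference is $\ip{\Delta(s)}{\Delta'(s)}+O(h)$, where
$\Delta(s)$ is the change in the first tree's output state at $s$ when its coin
is flipped. By~\eqref{MI}, the mutual information is within a factor $C$ of
$\theta^{-2}(\ip{\Delta(s)}{\Delta'(s)}+O(h))^2$. By Lemma~\ref{lem:regular}(a),
\eqref{dens} and~\eqref{holder}, we may replace $\Delta(s)$ by $\Delta_i$ and
$\Delta'(s)$ by $\Delta'_{i'}$, with an expected error that vanishes as
$\tau\to0$ and then $h\to0$.

Finally, removing the joining term and making each special message use its first
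state changes the cost by at most $3$, whatever $K$ is. This changes the law of
$\mathcal E_s$ by a factor of at most $C$. Undoing the collapse changes it by
$O(h)$. What remains is two independent trees with densities $e^L$ and $e^{L'}$.
Therefore
\[
 C^{-1}\|M_K\|^2-\delta\ \leq\ \theta^2h^{-1}\|\Phi'_{k,K}\mu\|^2
 \ \leq\ C\|M_K\|^2+\delta,
\]
where $\lim_{h\to0}\limsup\delta=0$. The case $K=0$ compares $\|\mu\|^2$ with
$\|M_0\|^2$. Now~\eqref{linear} follows from Lemma~\ref{lem:stable}.

\emph{Changing all leaves.} The message $g(\tilde\omega)$ is a function of the
observation and independent randomness. So, in the positive semidefinite order,
\[
 \Sigma_{k+K}(\theta)\preceq
 \E\,e^{L(\omega)}\bigl(g(\omega)-g(\tilde\omega)\bigr)^{\otimes2}.
\]
Condition on $\mathcal T$, its fields and their outcomes, and the unordered pairs
$\{\omega_i,\tilde\omega_i\}$. Then $\omega$ is a uniform point of an
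$N$-dimensional cube, and $\tilde\omega$ is its antipode. By Enflo's inequality
(immediate from the Fourier expansion), the average of
$(g(\omega)-g(\tilde\omega))^{\otimes2}$ over the cube is at most that of
$\sum_i\Delta_i^{\otimes2}$.

Let $W_j$ be the largest squared increment of $L$ along an edge of the cube in
direction $j$. Always $W_j\leq4/\theta^2$. If at most one $j$ has $W_j>N^{-2}$,
then $e^L$ is constant on the cube up to a factor $C$. Otherwise every $i$ has
some $j\neq i$ with $N^2W_j>1$, and we use $e^L\leq C^{|\mathcal T|}$, where
$|\mathcal T|$ counts vertices, fields and leaves. Thus
\begin{equation}\label{MZ}
 \Sigma_{k+K}(\theta)\preceq CM_K+Z,\qquad
 Z=\E\,C^{|\mathcal T|}\sum_{i\neq j}W_j\,\Delta_i^{\otimes2}.
\end{equation}

\emph{The error term.} By~\eqref{dens} and linearity, an increment of $L$ in
direction $j$ has the form
\[
 \int_\theta^\infty\bigl(\ip{x^j_s-\tilde x^j_s}{y_s}
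   -\ip{x^j_\theta-\tilde x^j_\theta}{y_\theta}\bigr)\frac{ds}{s^2},
\]
where the $y_s$ are messages independent of the $j$th pair given $\mathcal T$.
For $s\geq\theta$ and any message $y$ we have
$\E\ip{x^j_s-\tilde x^j_s}y^2\leq2\|\Sigma_k(s)\|$, since
$\Y_s\subseteq\Y_\theta$. Bounding the maximum $W_j$ by a sum, we find that the
total weight in $Z$ satisfies
\[
 \limsup\E\,C^{|\mathcal T|}\sum_{i\neq j}W_j\leq C_KU_k(\theta).
\]
Also $W_j\leq r_j^2$, where
\[
 r_j=\int_\theta^\infty\bigl(\|x^j_s-\tilde x^j_s\|
   +\|x^j_\theta-\tilde x^j_\theta\|\bigr)\frac{ds}{s^2}
\]
depends only on the $j$th pair. For a message $z$, linearity writes
$\ip{\Delta_i}z$ as the inner product of $x^i_\theta-\tilde x^i_\theta$ with a
vector of norm at most $2$ that does not depend on the $i$th pair. Averaging over
that pair first gives $\ip z{Zz}\leq C_K\|\Sigma_k(\theta)\|\,\E r_1^2$. Each
$\Delta_i$ is a difference of two messages, so
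\[
 \limsup\|Z\|^2
 =\limsup\E\,C^{|\mathcal T|}\sum_{i\neq j}W_j\ip{\Delta_i}{Z\Delta_i}
 \leq C_KU_k(\theta)^2\limsup\E r_1^2 .
\]
With~\eqref{linear} and~\eqref{MZ}, this gives
\[
 \limsup\|\Sigma_{k+K}(\theta)\|\leq
 \Bigl(Ct^{K/2}+C_K\bigl(\limsup\E r_1^2\bigr)^{1/2}\Bigr)U_k(\theta).
\]
Choose $K$ so that the first term is at most $1/4$. The second is at most $1/4$
when $\theta$ is large, since $r_1\leq4/\theta$. By Lemma~\ref{lem:compact}(a), it
is also at most $1/4$ when $U_k(\theta)$ is small.
\end{proof}

\begin{thmpf}{Proposition~\ref{prop:decode}}
Put $\theta_*=\theta/2$. Take $\gamma$ and a regular $\Theta>\theta$ from
Lemma~\ref{lem:contract}, and then $w<\theta_*$ from Lemma~\ref{lem:window}.
Iterating Lemma~\ref{lem:contract} gives $\inf_kU_k(\Theta)=0$. Suppose that
$\inf_kU_k(a)=0$ for a regular $a\in[\theta,\Theta]$. Lemma~\ref{lem:window} gives
a $k$ with $U_k(a-w)\leq\gamma$, and Lemma~\ref{lem:contract} then gives
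$\inf_kU_k(a-w)=0$. Continue from a regular point of $(a-w,a-w/2)$. After finitely
many steps we pass $\theta$.
\end{thmpf}

\section{Exact solution of random MAX 2-SAT}\label{sec:exact}

From here on, $o(1)$ refers to $n\to\infty$. We continue to treat \maxxor\ at the
same time.

\subsection{Beliefs and slack}

Fix $t$ and a regular $\theta<1$ with $2(1-t)d\leq\theta$. A message $x$ of law
$\rho_R$, attached with sign $\eta$ to a spin fixed at $\xi$, has conditional
value $\psi^\circ(\xi)=\ip{x_\theta}{\eta\xi}$. Here $\eta\xi$ is a constant
message. Our \emph{decoder} is $\psi=\E[\psi^\circ\mid\Y_\theta]$, set to zero on
trees above some size. By Proposition~\ref{prop:decode} we can choose $R$ and this
size so that $\E\max_\xi|\psi(\xi)-\psi^\circ(\xi)|$ is as small as we wish, for
all sufficiently small $\tau$ in our sequence.

In the system $H_t$, let $z$ list the positions, signs and messages of the fields,
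and the outcomes of their steps above $\theta$. For each end $v$ of a constraint
$e$, unroll the depth-$R$ tree that $v$ sees through $e$, regarding all further
constraints and fields at depth $R$ as leaves. The decoder gives a function
$\psi_{e\to v}$ of $\sigma_v$. A \emph{site} is a vertex or a constraint. The
\emph{beliefs} of the sites are
\[
 \beta_v=\sum_{e\ni v}\psi_{e\to v},\qquad
 \beta_e=\kappa_e+(\beta_u-\psi_{e\to u})+(\beta_v-\psi_{e\to v})
 \quad\text{for }e=uv .
\]
Whatever the functions $\psi$ are, they satisfy the reparametrization identity
of~\cite{WJW},
\begin{equation}\label{repar}
 \sum_e\kappa_e=\sum_e\beta_e-\sum_v(\deg v-1)\beta_v .
\end{equation}
The \emph{slack} of a site $\alpha$ is
$\slk_\alpha=\min\{1,\beta_\alpha(\sigma)-\min\beta_\alpha\}$. The total slack is
$\Slk(z,\sigma)=\sum_\alpha\slk_\alpha$.

\begin{lemma}\label{lem:gain}
Let $f$ be the cost of a single site $\alpha$, each of whose vertices has
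$\mathrm{Poisson}(d)$ inputs of law $\rho_{R+1}$. The decoder can be chosen so that
$\E[\val f-\val(f-\slk_\alpha)]\leq5\theta$ for all small $\tau$.
\end{lemma}

\begin{proof}
The slack looks only to depth $R$. By linearity, and since $\|\rho_1-\pi\|\to0$
with $\tau$, we may therefore take the inputs to have law $\rho_R$. With
probability at most $2(1-t)d\leq\theta$ one of them is itself a field, and then we
bound the gain by $1$.

Otherwise let $\beta^\circ$ be the belief formed from the true values
$\psi^\circ$. If the spins of $\alpha$ are fixed, the conditional value of $f$ at
$\theta$ is exactly $\beta^\circ$. There are at most four ways to fix them. Hence
$f_\theta\leq\min\beta^\circ+\tau\ln4$, while Lemma~\ref{lem:temp}(a) gives
\[
 (f-\slk_\alpha)_\theta\geq\min(\beta^\circ-\slk_\alpha)-\theta\ln4
 \geq\min\beta^\circ-2\max|\beta_\alpha-\beta^\circ|-\theta\ln4 .
\]
If there are $N$ inputs, then by~\eqref{chain} and~\eqref{dens} the gain is at most
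$(\theta+\tau)\ln4$ plus the mean of
$2e^{(N+2)/\theta}\max|\beta_\alpha-\beta^\circ|$. For an accurate decoder, this last
term has expectation below $\theta$.
\end{proof}

Fix such a decoder, and put $A=8+3d$. The next lemma says that in the finite
system, too, a reward for slack lowers the value very little.

\begin{lemma}\label{lem:reward}
There are $\lambda>0$ and $\tau\leq\lambda\theta$ such that
\[
 \tfrac1n\E\val(H_t-\lambda\Slk)-(1-t)\tfrac d2\|\pi\|^2\geq F-A\lambda\theta-o(1).
\]
\end{lemma}

\begin{proof}
We choose a small $\delta$, then $\lambda$, then $\tau$. Constants in $O(\cdot)$
may depend on $R$, but not on these three numbers.

Mark each site independently with probability $n^{-1/2}$. Put $\lambda_\alpha=1$
at marked sites and $\lambda_\alpha=\lambda$ elsewhere. Define $\varphi_\lambda(s)$
as in~\eqref{guerra}, using the cost $H_s-\sum_\alpha\lambda_\alpha\slk_\alpha$. The
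marks change it by $o(1)$. Let $\mathcal R=[G-\pi,G-\pi]\in[0,2]$, computed in this
system. A new constraint or field alters the slack only within distance $R+2$, so
\begin{equation}\label{deriv}
 \varphi_\lambda'(s)=\tfrac d2\E\mathcal R+O(\lambda)+o(1).
\end{equation}
By~\eqref{guerra}, $F-\tau\leq\varphi\leq F+\tau+o(1)$ throughout $[0,1]$. Also
$\varphi_\lambda=\varphi+O(\lambda)+o(1)$. So there is an $s\in[t-\delta,t]$,
depending on $n$, at which $\E\mathcal R=O(\lambda/\delta)+o(1)$. We work at this
$s$.

Let $\alpha$ be a typical unmarked vertex or constraint. By~\eqref{chain},
$(1-\lambda)$ times its mean slack under the tilt is at most the decrease in value
caused by marking it. We compare this decrease with the gain in
Lemma~\ref{lem:gain}.

W.h.p.\ the neighborhood of $\alpha$ to depth $R+1$ is a tree with no other marks.
Call the constraints leaving its last level \emph{legs}. The \emph{type} of the
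neighborhood specifies the signed tree, whether $\alpha$ is marked, and the number
and inner signs of the fields and legs at each vertex. It does not specify the
messages. A finite set of types, chosen independently of $\lambda$ and $\tau$,
accounts for as much of the probability as we like.

Condition on one such type and remove one leg. The decoders of $\alpha$ do not see
this leg. Up to relabelling and an $o(1)$ error in total variation, what remains is
the unconditioned system biased by its number of sites of the reduced type. That
number has mean $\Omega(\sqrt n)$, and it is concentrated by the usual
second-moment calculation for tree neighborhoods. So the bias is negligible, and
the remaining system still has $\E\mathcal R=O(\lambda/\delta)+o(1)$.

Let $y$ be the signed spin to which the leg was attached. On average, restoring the
leg raises the value by $[y,G]$, and attaching a field in its place raises it by
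$[y,\pi]$. In both cases the change in the rewards contributes an error
$O(\lambda)+o(1)$. By Cauchy--Schwarz, $|[y,G-\pi]|\leq\sqrt{\mathcal R}$. We may
thus replace the legs by fields one at a time, whether or not $\alpha$ is marked.
The total expected error is $O(\sqrt{\lambda/\delta})+o(1)$, with a constant
depending on the type.

When no legs remain, the neighborhood is a separate component. The effect of
marking $\alpha$ is then, up to $O(\lambda)$, the gain in Lemma~\ref{lem:gain}. The
laws of the type at $s$ and at $t$ differ by $O(\delta)$. So for suitable $\delta$
and $\lambda$, the mean slack of $\alpha$ is at most $6\theta$.

The expected number of sites is at most $(1+d/2)n$. By~\eqref{chain},
\[
 \varphi_\lambda(s)\geq\varphi(s)-(6+3d)\lambda\theta-o(1).
\]
Finally $\varphi(s)\geq F-\lambda\theta$, and~\eqref{deriv} gives
$\varphi_\lambda(t)\geq\varphi_\lambda(s)-O(\lambda\delta)-o(1)$. For small $\delta$
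this last loss is at most $\lambda\theta$.
\end{proof}

\subsection{Guessing the fields}

Let $I_t$ consist of the first $\mathrm{Poisson}(tcn)$ constraints of our instance.
W.h.p.\ it omits between $0$ and $(1-t)dn$ of them. Slack is computed in $I_t$. Let
$\pr_z$ be the untilted law of $z$, which is a product over the vertices.

\begin{proposition}\label{prop:guess}
Let $\e>0$ and $\theta_0\in(0,1/2)$. For $t$ close enough to $1$ there are a
regular $\theta\in[\theta_0,2\theta_0]$, a law $\pi$ and a decoder with the following
property. W.h.p.\ the instance has an optimal assignment $\sigma^*$ with
\[
 \pr_z\bigl(\Slk(z,\sigma^*)\leq(A+2)\theta n\bigr)\geq e^{-\e n}.
\]
\end{proposition}

\begin{proof}
For each way of fixing at most $2(1-t)dn$ variables, take the lexicographically
first assignment that minimizes the cost of $I_t$ subject to those values. Call
these assignments \emph{candidates}. W.h.p.\ some candidate is optimal for the whole
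instance: fix the variables of the omitted constraints as in any optimum.

Take $t$ so close to $1$ that there are at most $e^{\e n/3}$ candidates and
$2(1-t)d\leq\theta_0\min\{1,\e/3\}$. Choose a regular
$\theta\in[\theta_0,2\theta_0]$, and apply Lemma~\ref{lem:reward}. Let $B$ be the set
of candidates that fail the displayed inequality. It depends only on $I_t$. We show
that w.h.p.\ $B$ contains no optimum.

Condition on $I_t$, suppose $B\neq\emptyset$, and let $\val_B$ denote values with
the cost set to $+\infty$ off $B$. Consider the tilt of $H_t$ restricted to $B$.
W.h.p.\ there are at most $2(1-t)dn$ fields. The conditional values
in~\eqref{dens} then differ by at most this number, so the tilted law of $z$ has
density at most $e^{\e n/3}$. By a union bound, with tilted probability $1-o(1)$
every $\sigma\in B$ has $\Slk(z,\sigma)>(A+2)\theta n$. Hence by~\eqref{chain},
\[
 \E[\val_BH_t\mid I_t]\geq
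 \E[\val(H_t-\lambda\Slk)\mid I_t]+(A+2)\lambda\theta n-o(n).
\]
Adding a constraint changes the first term on the right by an amount with bounded
second moment. By the Poincar\'e inequality for Poisson processes, that term has
variance $O(n)$. So w.h.p.\ it obeys the bound of Lemma~\ref{lem:reward}.

The interpolation~\eqref{guerra} on $[t,1]$ is valid with $I_t$ and $B$ held fixed,
since Lemma~\ref{lem:psd} allows any base. Replacing the Poisson number of further
constraints by the actual number changes values by $o(n)$. Also
$\val_BH\leq\min_BH+\tau n$. Altogether, w.h.p.\ $I_t$ is such that
\[
 \E[\min\nolimits_BH\mid I_t]\geq(F+2\lambda\theta-\tau)n-o(n)
 \geq(F+\lambda\theta)n-o(n).
\]
By Azuma's inequality, $\min_BH$ is w.h.p.\ within $o(n)$ of its conditional mean,
whereas $\min H=Fn+o(n)$ w.h.p.
\end{proof}

\subsection{From small slack to an exact optimum}

\begin{thmpf}{Theorem~\ref{thm:main}}
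Let $\e$ be small; we obtain success probability $\exp(-O(\e\ln(1/\e))n)$, which
suffices. Put $J=\lceil1/\e\rceil$. Choose $d_0$ so that w.h.p.\ at most $\e n$
vertices have degree above $d_0$, and put $\gamma=1/(3Jd_0)$. Apply
Proposition~\ref{prop:guess} with $\theta_0=\e\gamma/(4A+8)$ and
$2(1-t)d\leq\e$.

The algorithm's labels contain the following independent choices:
\begin{itemize}
\item a guess of the omitted constraints, each chosen with probability $\e$;
\item a sample $z$ from $\pr_z$;
\item a uniform color for each vertex, from a large fixed palette;
\item a set of \emph{pinned} vertices, each chosen with probability $\e$ and given a
uniform value;
\item a spare fair bit for each vertex.
\end{itemize}
The decoder ignores large trees, so finitely many labels suffice.

The algorithm computes beliefs, and forms the 2-\textsc{cnf} formula $\Psi$ stating
that every site with an unpinned vertex has slack at most $\gamma$. It solves $\Psi$
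by a bounded version of the method of Even, Itai and Shamir~\cite{EIS}, starting from
the pinned values and taking the colors in turn. At an unset vertex $v$ it tries both
values, following the implications of the newly set literals. A trial \emph{closes} if
it ends without violating a clause, having set at most $J$ variables. If some trial
closes, the algorithm keeps one such trial. Otherwise it gives $v$ its spare bit, and
keeps the first $J$ variables set in that trial. Any conflicts are resolved
arbitrarily. This is a local algorithm.

Suppose that the omitted constraints are guessed correctly, and that
$\Slk(z,\sigma^*)\leq(A+2)\theta n$. Let $S$ consist of
\begin{itemize}
\item the vertices of omitted constraints;
\item the vertices of degree above $d_0$;
\item the vertices of sites at which $\sigma^*$ has slack above $\gamma$;
\item the vertices joined to another of the same color by a path of length at most
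$2J+4$ through vertices of degree at most $d_0$.
\end{itemize}
For a large palette, $|S|\leq4\e n$ with probability at least $1/2$ over the colors.
Suppose further that the pinned set is $S$, with the values of $\sigma^*$. Together,
these events have probability $\exp(-O(\e\ln(1/\e))n)$. Given them, vertices of the
same color do not interfere, and we may think of the vertices as acting one at a time.

We maintain a reference assignment that is optimal, satisfies $\Psi$, and extends the
values set so far. Initially it is $\sigma^*$.

If a trial closes and is kept, overwrite the reference with it. The result satisfies
$\Psi$, because every clause with a literal made false by the trial has its other
literal set true. At most $J$ variables have changed, none of them in $S$. Every site
containing one of them has slack at most $\gamma$ both before and after. By
\eqref{repar}, $H$ changes by at most $2Jd_0\gamma<1$. As $H$ is an integer, the new
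reference is still optimal.

If neither trial closes, consider the one that agrees with the reference at $v$. All
its implications agree with the reference, so it violates no clause, and it must set
more than $J$ variables. With probability $1/2$ the spare bit selects this trial. Each
such success sets $J$ variables, so at most $n/J$ successes are needed. Thus with
further probability at least $2^{-\e n}$, the output equals the reference.
\end{thmpf}

\begin{thmpf}{Theorem~\ref{thm:exact}}
Repeat the algorithm of Theorem~\ref{thm:main}, for the parameter $\e/3$, about
$e^{\e n/2}$ times, and keep the best output. The label probabilities may be taken
to be dyadic rationals, since a small enough change in them has an arbitrarily small
effect on the exponent. There are then only countably many local algorithms. For the
second assertion, run them all repeatedly in parallel, giving the $i$th a share
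$2^{-i}$ of the time.
\end{thmpf}

\section{Approximation in linear time}\label{sec:approx}

We now show that a local algorithm that succeeds with probability $e^{-\e n}$ can be
modified so that it nearly succeeds w.h.p. The counting step is of the kind used for
entropy inequalities on random regular graphs~\cite{BS}. The correction step resembles
the substate argument of Jain, Radhakrishnan and Sen~\cite{JRS}.

\begin{thmpf}{Theorem~\ref{thm:approx}}
Constants $C$ depend only on $c$. Call the two ends of a constraint its tail and its
head. Implement the algorithm of Theorem~\ref{thm:main} as a protocol with a bounded
number of rounds and a finite alphabet. Tails speak in odd rounds and heads in even
rounds, and the last two symbols on a constraint are its two signed spins. W.h.p.\
short cycles affect only $o(n)$ constraints, so they may be ignored.

The cost of a constraint is a function of its transcript $w$. The empirical law of the
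transcripts has only polynomially many possible values. So for large $n$ some value
$p$, with $c\,\E_p\kappa\leq F+\e$, occurs with probability at least $e^{-2\e n}$.
Write $p(w)=q_1(w)q_2(w)$. Here $q_1(w)$ is the product of the conditional
probabilities, under $p$, of the tail's symbols given the earlier symbols, and
$q_2(w)$ is the same for the head. We regard $q_1$ and $q_2$ as randomized strategies,
defined arbitrarily after prefixes of probability zero.

\emph{Isolated vertices nearly reproduce $p$.} An \emph{isolated vertex} has
$\mathrm{Poisson}(c)$ tails and $\mathrm{Poisson}(c)$ heads, with random signs and
labels (a constraint's label is held by its tail). It runs the protocol against
independent simulated partners, which follow $q_2$ at its tails and $q_1$ at its
heads. Let $p_1$ be the law of the transcript at a typical tail. Then $p_1=r_1q_2$,
where $r_1$ is the strategy that the vertex presents at this tail.

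The true instance is obtained from $n$ vertices with these Poisson degrees by
conditioning on there being $m$ tails and $m$ heads, and matching them uniformly. The
conditioning costs a polynomial factor. Prescribe a transcript at every tail and head,
consistently with the protocol at each vertex, and with empirical law $p$ on both
sides. The run produces these transcripts exactly when the matching pairs equal
transcripts. This has probability
\[
 \frac{\prod_w(mp(w))!}{m!}\leq n^{O(1)}\prod_wp(w)^{mp(w)}
 =n^{O(1)}\prod_{\text{tails}}q_2(w)\prod_{\text{heads}}q_1(w).
\]
The last product is the probability of the same transcripts at isolated vertices.
Summing, we find that $n$ independent isolated vertices have exactly $mp(w)$ tails
with transcript $w$, for every $w$, with probability at least $e^{-3\e n}$.

The number of tails with transcript in a set $W$ is a sum of $n$ independent
variables. Each is dominated by $\mathrm{Poisson}(c)$ and has mean $cp_1(W)$. So
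Bernstein's inequality gives
\begin{equation}\label{tv}
 |p(W)-p_1(W)|\leq C\sqrt\e\qquad\text{for every }W.
\end{equation}
The same holds for heads. Fix this $p$ from now on.

\emph{Correcting the strategies.} Put $\delta=\e^{1/4}$. We place a gate between each
tail and its constraint. The gate starts open with probability $1-\delta$, and while
open it passes symbols both ways. It closes for good when the vertex proposes a symbol
that would create a prefix $w$ with $(1-\delta)r_1(w)>q_1(w)$. Once closed, it
continues the conversation with its own vertex by simulating $q_2$.

It remains to say what a closed gate sends outward. Let $a(w)$ be the probability of
sending the tail's symbols in the prefix $w$ with the gate still open, when fed the
head's symbols in $w$. This is either $(1-\delta)r_1(w)$ or $0$, and $a(w)\leq q_1(w)$.
After a prefix $w$, a gate that is closed or just closing sends the symbol $x$ with
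probability proportional to $q_1(wx)-a(wx)$. By induction on the length of $w$, a gated
isolated vertex presents exactly the strategy $q_1$.

Let $W$ be the set of transcripts having an offending prefix. Summing over minimal such
prefixes gives $p(W)\leq(1-\delta)p_1(W)$. So $p_1(W)\leq C\sqrt\e/\delta$
by~\eqref{tv}. Against a partner following $q_2$, the gate therefore ends closed with
probability at most $C\e^{1/4}$. We gate the heads in the same way.

Run the gated protocol on the Poisson tree. Disjoint subtrees are independent. So by
induction on the rounds, the subtree behind each tail presents $q_1$, the subtree behind
each head presents $q_2$, and every vertex has the view of an isolated vertex. The
transcript on a constraint thus has law $p$. Unless one of its two gates has closed, its
last two symbols are the true signed outputs. The expected cost per vertex is therefore
at most $F+C\e^{1/4}$. The cost of a local algorithm on the random instance, divided by
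$n$, converges in probability to its value on the tree. Since $\e$ was arbitrary, the
theorem follows.
\end{thmpf}

\section{Random MAX CUT}\label{sec:cut}

Let $F$ and $\pi$ be those of \maxxor. Given a graph, assign independent uniform signs
$\zeta_v$ to its vertices and $\zeta_e$ to its edges. Give the edge $e=uv$ the signs
$\zeta_e\zeta_u$ and $\zeta_e\zeta_v$. The cost of $\sigma$ in this \textsc{xor} instance
is the number of edges left uncut by $(\zeta_v\sigma_v)_v$, and the change of variables
is local. On any tree, the resulting signs are independent and uniform. Thus the
instance has the same local limit as random \maxxor.

\begin{thmpf}{Theorems~\ref{thm:main}--\ref{thm:approx} for max cut}
The algorithm of Section~\ref{sec:approx} achieves the same asymptotic cost here as on
\maxxor. Hence $\limsup_n n^{-1}\E\min H\leq F$.

In the interpolation, let $G$ now be the uniform law on the functions
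$\zeta_v\sigma_v$. A new edge costs $\kappa(\zeta_u\sigma_u,\zeta_v\sigma_v)$, and on
average raises the value by $[G,G]$. A field costs
$\kappa(\eta\sigma_v,x)=\kappa(\zeta_v\sigma_v,\eta\zeta_vx)$. As $\pi$ is symmetric, on
average it raises the value by $[G,\pi]$. So~\eqref{guerra} holds for $\nu=\pi$, and
letting $\tau\to0$ gives $\liminf_n n^{-1}\E\min H\geq F$. The limit is therefore $F$,
and Theorem~\ref{thm:approx} follows.

Section~\ref{sec:exact} used only this limit, the interpolation, and the local structure
of the instance. It applies with the signs $\zeta_v$ counted as part of the system and of
$I_t$, and with $y=\zeta_u\sigma_u$ for a leg at $u$. This proves
Theorems~\ref{thm:main} and~\ref{thm:exact}.
\end{thmpf}

\section{Conclusions and open problems}

At every constant density, random \maxtsat\ and random \maxcut\ can be approximated
arbitrarily well in linear time, and solved exactly in subexponential time.

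The most immediate question is the true cost of an exact solution. Is it at most
$\exp(n^\alpha)$ for some $\alpha<1$? Our compactness arguments give no rate, and they
give no useful bound on the radius needed for a given accuracy.

Finding an optimum is also different from proving that it is one. We do not know whether
a tight upper bound on the number of satisfiable clauses can be certified in
subexponential time.

Finally, Lemma~\ref{lem:four} divides a vertex into two halves, each symmetric under a
change of sign. It would be interesting to know what can replace this for regular graphs
of odd degree, for minimum bisection, and for cuts into three parts.

\end{document}
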